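\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\CC}{\mathbf C}
\newcommand{\PP}{\mathbf P}
\newcommand{\ms}[1]{\mathscr #1}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\RD}{RD}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\HH}{H}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{claim}[lem]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{example}[lem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[lem]{Remark}

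\title{Hilbert's thirteenth problem and supersingular K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that in every characteristic $p$ in which $105$ is not a square, the general equation of degree seven can be solved by algebraic functions of two variables. Unless $p\equiv 5\pmod{12}$, the reduction to two parameters requires only square and cube roots. The proof finds points on twisted forms of a supersingular K3 surface with an action of $A_7$, by lifting these forms to characteristic $0$ and using the birational geometry of their moduli spaces of sheaves.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the number of parameters needed to solve the general equation of degree seven. The classical method of Bring and Hamilton uses radicals to bring this number down to three. The algebraic form of Hilbert's thirteenth problem predicts that it cannot be brought down to two, even with the help of arbitrary algebraic functions of two variables. We show that this prediction fails in half of all characteristics.

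Let $k$ be an algebraically closed field of characteristic $p>0$, and consider the polynomial
$$f(x)=x^7+a_1x^6+\cdots+a_7$$
over $K=k(a_1,\ldots,a_7)$. Call a field extension an \emph{$m$-tower} if it is a finite succession of extensions of degree at most $m$.

\begin{thm}\label{thmA}
Suppose $105$ is not a square modulo $p$. There are a $6$-tower $K'/K$, over which $f$ remains irreducible, and a generator $\theta$ of $K'[x]/(f)$ over $K'$, such that the coefficients of the minimal polynomial of $\theta$ generate a field of transcendence degree at most $2$ over $k$. In particular,
$$\RD_p(7)\leq 2.$$
If moreover $p\not\equiv 5\pmod{12}$, then $K'$ can be obtained from $K$ by successively adjoining square roots and cube roots.
\end{thm}

Here $\RD_p(n)$ is the \emph{resolvent degree}. It is the least $d$ such that a root of the general polynomial of degree $n$ lies in a tower of finite extensions, each of which descends to a field of transcendence degree at most $d$ over $k$. The primes in the theorem are
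$$11,\ 17,\ 19,\ 29,\ 31,\ 37,\ 43,\ 47,\ \ldots$$
They have density $1/2$, and the assertion about radicals holds for a set of primes of density $3/8$.

We deduce Theorem \ref{thmA} from a result on points of K3 surfaces over arbitrary fields.

\begin{thm}\label{thmB}
Let $X$ be a K3 surface over a field $F$ of characteristic different from $2$. Let $H\in\Pic_{X/F}(F)$ be geometrically primitive, nef and big, with $H^2=2e$ and $e\nmid 15$. Consider the equations
$$\mathrm{(I)}\ \ 4ey^2-z^2=3,\qquad \mathrm{(II)}\ \ 2ey^2-z^2=-3,\qquad \mathrm{(III)}\ \ ey^2-z^2=1.$$
If \textup{(I)} or \textup{(II)} has an integer solution, then $X$ has a point over a $4$-tower of $F$. If \textup{(III)} has an integer solution, then $X$ has a point over a $6$-tower of $F$.
\end{thm}

The link between the theorems is the supersingular K3 surface of Artin invariant $1$, on which $A_7$ acts when $105$ is not a square modulo $p$. One of $-3$, $3$, $-1$ is always a square modulo $p$, and this will give an invariant class $H$ satisfying the corresponding one of the three equations. The action of $A_7$ does not lift to characteristic $0$. However, a twist of the pair $(X,H)$ by an $A_7$-extension does lift, to a surface that is no longer isotrivial. The points are found on this lift.

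\subsection{Outline}
Section \ref{sec:towers} shows that points over towers can be specialized. In Section \ref{sec:fourfolds} we find such points on two families of hyperk\"ahler fourfolds. Theorem \ref{thmB} is proved for surfaces of Picard number one in Section \ref{sec:rankone} and in general in Section \ref{sec:lifting}. We construct the action of $A_7$ and the class $H$ in Section \ref{sec:action}, and we prove Theorem \ref{thmA} in Section \ref{sec:septic}.

\subsection{History}
The bounds $\RD_0(6)\leq 2$ and $\RD_0(7)\leq 3$ go back to Hamilton, and Hilbert conjectured that they are equalities \cite{Hil00,Hil27}; see \cite{FW}. Later improvements of the classical bounds, such as \cite{RSc}, concern larger degrees. Reichstein proved that $\RD_p(n)\leq\RD_0(n)$ (Theorem 1.3 of \cite{Rei}).

The closest earlier result is that of Edens and Reichstein \cite{ER}, who showed that $\RD_p(7)\leq 2$ for $p=3,5,7$. These primes divide the order of $S_7$, and I know of no published case with $p>7$. The same paper records the expectation that the resolvent degree of a finite group is the same in characteristic $0$ as in any characteristic prime to its order. By Theorem \ref{thmA}, that expectation and Hilbert's conjecture cannot both be correct.

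The translation of resolvent problems into questions about points on twisted varieties is standard \cite{DR,FKW}. Solvable points on curves and rational surfaces were studied by P\'al \cite{Pal}. The group $A_7$ appears in the list of Dolgachev and Keum \cite{DK}. The existence of its action, under exactly our condition on $p$, is due to Ohashi and Sch\"utt \cite{OS}. We construct the action again, by Kond\=o's method \cite{Kon}, because we need its invariant lattice.

The geometry behind our three equations is also known over $\CC$. Equation (I) is the condition of Hassett \cite{Has} and Addington \cite{Add} for $X^{[2]}$ to be birational to the variety of lines on a cubic fourfold. Equation (III) plays the same role for double EPW sextics \cite{DM}. Equation (II) detects a Lagrangian $\PP^3$ in a birational model of $X^{[3]}$, as in \cite{Bak}.

\section{Some remarks on towers and specialization}\label{sec:towers}

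\begin{defn}
A scheme or algebraic space $V$ over a field $F$ is \emph{$m$-accessible} if $V(F')\neq\emptyset$ for some $m$-tower $F'/F$.
\end{defn}

This property is preserved by arbitrary extensions of $F$, and it can be checked after replacing $F$ by an $m$-tower. By the Lang--Nishimura lemma, it is a birational invariant of smooth proper geometrically integral $F$-varieties.

\begin{example}\label{ex:SB}
A Severi--Brauer threefold splits over an extension of degree at most $4$, so it is $4$-accessible. A Severi--Brauer fivefold splits over a $3$-tower, since a central simple algebra of degree $6$ is a tensor product of algebras of degrees $2$ and $3$.
\end{example}

\begin{lem}\label{lem:spec}
Let $A$ be a regular local ring and $\ms V\to\Spec A$ a proper algebraic space. If the generic fiber is $m$-accessible, then so is the closed fiber.
\end{lem}
\begin{proof}
Suppose first that $A$ is a discrete valuation ring. Choose an $m$-tower over its fraction field in which $\ms V$ has a point, and extend the valuation to the top of the tower. The residue degree at each step is at most $m$, so the residue fields form an $m$-tower. The point specializes by the valuative criterion (Tag 0A40 of \cite{Stacks}).

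In general, let $t$ be part of a regular system of parameters. The ring $A_{(t)}$ is a discrete valuation ring whose residue field is the fraction field of the regular local ring $A/(t)$. We conclude by induction on $\dim A$.
\end{proof}

\begin{cor}\label{cor:generic}
Let $\ms S$ be a smooth Deligne--Mumford stack over $\Q$, and let $\ms V\to\ms S$ be proper and representable. Suppose that the fiber over $\Spec F\to\ms S$ is $m$-accessible whenever the image of $\Spec F$ is a generic point of $\ms S$. Then the fiber over every field-valued point of $\ms S$ is $m$-accessible.
\end{cor}
\begin{proof}
An $F$-point of $\ms S$ has an effective universal deformation over a ring $A=F[[t_1,\ldots,t_n]]$. The morphism $\Spec A\to\ms S$ is flat, so it sends the generic point to a generic point. Now apply Lemma \ref{lem:spec}.
\end{proof}

\section{Points on two families of hyperk\"ahler fourfolds}\label{sec:fourfolds}

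In this section $F$ has characteristic $0$. For a divisor class $h$ on a hyperk\"ahler variety, $h^2$ denotes its Beauville--Bogomolov square. The \emph{divisibility} of $h$ is the greatest common divisor of its pairings with integral classes of degree $2$.

\begin{lem}\label{lem:lines}
The variety of lines on a smooth cubic fourfold $Y\subset\PP^5_F$ is $3$-accessible.
\end{lem}
\begin{proof}
Intersecting with a line gives a point of $Y$ over an extension of degree at most $3$. Move this point to $[1:0:\cdots:0]$, so that $Y$ has equation
$$x_0^2g_1+x_0g_2+g_3=0$$
with $g_i$ a form of degree $i$ in $x_1,\ldots,x_5$. The lines on $Y$ through the point correspond to the common zeros of $g_1,g_2,g_3$ in $\PP^4$.

Diagonalize $g_2$ on the four-dimensional space $\ker g_1$. After adjoining square roots, it has a totally isotropic subspace of dimension $2$. On the corresponding projective line, $g_3$ has a zero of degree at most $3$.
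\end{proof}

\begin{prop}\label{prop:fourfold}
Let $M$ be a hyperk\"ahler fourfold of $\mathrm{K3}^{[2]}$-type over $F$, with an ample class $h\in\Pic_{M/F}(F)$.
\begin{enumerate}
\item If $h^2=6$ and $h$ has divisibility $2$, then $M$ is $3$-accessible.
\item If $h^2=2$, then $M$ is $6$-accessible.
\end{enumerate}
\end{prop}
\begin{proof}
In each case the pairs $(M,h)$ form a smooth Deligne--Mumford stack over $\Q$, and this stack is geometrically irreducible (\cite{Apo}; see also Section 3 of \cite{DM}). In case (1) its general member is the variety of lines on a smooth cubic fourfold, with the Pl\"ucker polarization \cite{BD}. In case (2) its general member is a double EPW sextic, for which $|h|$ defines a double cover of a sextic hypersurface in $\PP^5$ \cite{OG}. By Corollary \ref{cor:generic}, we may assume that $(M,h)$ has this form over $\overline F$.

For (1), recall that every polarized isomorphism between the varieties of lines of two smooth cubic fourfolds is induced by a projective equivalence of the cubics (Proposition 4 of \cite{Cha}). The equivalence is unique, since every point of a cubic fourfold is an intersection of lines on it. Galois descent therefore identifies $M$ with the variety of lines on a cubic hypersurface in a Severi--Brauer fivefold over $F$. We conclude by Example \ref{ex:SB} and Lemma \ref{lem:lines}.

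For (2), the class $h$ defines a morphism from $M$ to a Severi--Brauer fivefold, which we may assume is $\PP^5_F$. A general line meets the image of $M$ in a scheme of length $6$. Thus the image has a point of degree at most $6$, and this point lifts to $M$ over a further extension of degree at most $2$.
\end{proof}

\section{K3 surfaces of Picard number one}\label{sec:rankone}

Fix a finitely generated field $F\subset\CC$ and a K3 surface $X$ over $F$ with $\Pic(X_\CC)=\Z H$, where $H$ is ample and $H^2=2e$. For $n\geq 2$ we have
$$\NS(X^{[n]}_\CC)=\Z H\oplus\Z\delta,\qquad \delta^2=-2(n-1),$$
where $2\delta$ is the class of the locus of non-reduced subschemes. Every class in this lattice has a multiple that comes from an invertible sheaf on $X^{[n]}$.

\begin{lem}\label{lem:model}
Let $M'$ be a projective hyperk\"ahler manifold birational to $X^{[n]}_\CC$. Then $M'$ has a model $M$ over $F$ that is $F$-birational to $X^{[n]}$, and $\Aut(\CC/F)$ acts trivially on $\NS(M_\CC)$. If $M$ is $m$-accessible and $m\geq n$, then $X$ is $m$-accessible.
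\end{lem}
\begin{proof}
The birational map is an isomorphism in codimension $1$. Choose an ample invertible sheaf on $M'$ whose transform descends to an invertible sheaf $\ms L$ on $X^{[n]}$, and set
$$M=\Proj\bigoplus_{i\geq0}\HH^0(X^{[n]},\ms L^{\otimes i}).$$
Then $M_\CC=M'$. The map $X^{[n]}\dashrightarrow M$ is defined over $F$ and identifies the geometric N\'eron--Severi groups, which proves the first assertion.

If $M$ is $m$-accessible, then so is $X^{[n]}$. Hence $X$ has a subscheme of length $n$ over an $m$-tower, and any point of that subscheme has degree at most $n$.
\end{proof}

\begin{prop}\label{prop:I-III}
Suppose $e\nmid 15$. If \textup{(I)} has an integer solution, then $X$ is $3$-accessible. If \textup{(III)} has an integer solution, then $X$ is $6$-accessible.
\end{prop}
\begin{proof}
Take a solution with $y>0$. On $X^{[2]}_\CC$, let
$$h=2yH-z\delta\ \text{ in case (I)},\qquad h=yH-z\delta\ \text{ in case (III)}.$$
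This class lies in the positive cone. In case (I) it has square $6$ and divisibility $2$, and in case (III) it has square $2$.

No class $\kappa\in\NS(X^{[2]}_\CC)$ of square $-2$ or $-10$ is orthogonal to $h$. Otherwise $h$ and $\kappa$ would span a sublattice of finite index in a lattice of determinant $-4e$. Then $4e$ would divide $h^2\kappa^2$, which divides $60$.

For a projective fourfold of $\mathrm{K3}^{[2]}$-type, any positive class that is orthogonal to no such $\kappa$ can be carried, by reflections in divisor classes of square $-2$, to a class that is ample on a birational hyperk\"ahler model (Theorems 1.2, 12.1 and 12.3 of \cite{BM2}; see also Theorem 5.1 of \cite{DM}). These reflections preserve the square and the divisibility. The result now follows from Lemma \ref{lem:model} and Proposition \ref{prop:fourfold}.
\end{proof}

\begin{prop}\label{prop:II}
If \textup{(II)} has an integer solution, then $X$ is $4$-accessible.
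\end{prop}
\begin{proof}
Let $\Lambda=\Z\oplus\Z H\oplus\Z$ be the algebraic Mukai lattice of $X_\CC$, with $(r,c,t)^2=c^2-2rt$. It has signature $(2,1)$. In a solution of (II) the integer $z$ is odd. Write $z=2r-1$, so that $ey^2=2r^2-2r-1$, and put
$$v=(1,0,-2),\qquad s_1=(r,yH,2r-2),\qquad s_2=v-s_1.$$
Then $v$ is the Mukai vector of the ideal sheaf of three points, and
$$s_1^2=s_2^2=-2,\qquad (s_1,s_2)=4,\qquad (v,s_1)=(v,s_2)=2.$$
The lattice $R=\Z s_1\oplus\Z s_2$ has determinant $-12$. It is primitive in $\Lambda$, because no even lattice of rank $2$ has determinant $-3$.

Choose $u\in R\otimes\R$ close to $v$ and not proportional to a rational vector, so that $u^2>0$ and $(u,s_i)>0$. Let $w$ generate $R^\perp\subset\Lambda$. The vectors $u$ and $w$ span a positive definite plane that is orthogonal to no nonzero element of $\Lambda$. By Bridgeland's covering theorem (Theorem 1.1 of \cite{Bri}), after possibly changing the sign of $w$, the distinguished component of the space of stability conditions contains a point $\sigma_0$ with central charge
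$$Z(\xi)=-(u,\xi)+\sqrt{-1}\,(w,\xi).$$
Write $\ms P$ for the category of $\sigma_0$-semistable objects of phase $1$. It is abelian of finite length, and its simple objects are the stable ones.

\begin{claim}
For $i=1,2$, the category $\ms P$ contains a unique stable object $S_i$ with Mukai vector $s_i$, and $\dim\Ext^1(S_2,S_1)=4$. Every object of $\ms P$ with Mukai vector $v$ either is stable or has Jordan--H\"older factors $S_1$ and $S_2$.
\end{claim}
\begin{proof}
The Mukai vector $\xi$ of a stable object of $\ms P$ lies in $w^\perp=R$ and satisfies $\xi^2\geq-2$ and $(u,\xi)>0$. Write $\xi=\alpha s_1+\beta s_2$. The first inequality reads $\alpha^2-4\alpha\beta+\beta^2\leq1$, which forces $\alpha\beta\geq0$. The second then gives $\alpha,\beta\geq0$.

For a generic stability condition there is a semistable object with Mukai vector $s_i$ (Theorem 2.15 of \cite{BM2}). Apply this in a chamber adjacent to $\sigma_0$. After an even shift, we obtain an object $S_i\in\ms P$ with vector $s_i$. It is stable, because $s_i$ is indecomposable in the monoid $\Z_{\geq0}s_1+\Z_{\geq0}s_2$.

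If $S_i'$ is another such object, then $\chi(S_i,S_i')=2$. Serre duality gives a nonzero map in one direction, and this map is an isomorphism by stability. Stability and Serre duality also show that $\Ext^j(S_2,S_1)=0$ for $j\neq1$, so that $\dim\Ext^1(S_2,S_1)=(s_1,s_2)=4$. Finally, $s_1+s_2$ is the only nontrivial decomposition of $v$ in the monoid.
\end{proof}

Let $\sigma$ be a stability condition that is generic for $v$ and sufficiently close to $\sigma_0$, and for which $S_1$ has smaller phase than $S_2$. The moduli space $M'=M_\sigma(v)$ is a projective hyperk\"ahler sixfold birational to $X^{[3]}_\CC$ (Theorems 1.1 and 2.15 of \cite{BM2}). Its points represent objects of $\ms P$. Let $\Pi\subset M'$ be the locus of objects that are not $\sigma_0$-stable.

An object $E$ in $\Pi$ has factors $S_1$ and $S_2$, and $\Hom(S_2,E)=0$ by $\sigma$-stability. It is therefore a non-split extension
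$$0\to S_1\to E\to S_2\to0.$$
Conversely, every non-split extension of this form is $\sigma$-stable, since its only nonzero proper subobject in $\ms P$ is $S_1$ (see Lemma 9.3 of \cite{BM2}). Two extension classes give isomorphic objects exactly when they are proportional. Thus $\Pi$ is the image of an injective morphism $\PP^3\to M'$, and the normalization of $\Pi$ is $\PP^3$.

It remains to descend $\Pi$ to the model $M$ given by Lemma \ref{lem:model}. By the Positivity Lemma of Bayer and Macr\`i (Theorems 1.1 and 1.4 of \cite{BM1}), $\sigma_0$ determines a class $\lambda\in\NS(M')\otimes\R$ with the following property. An irreducible curve has degree $0$ against $\lambda$ if and only if two general points on it have the same Jordan--H\"older factors in $\ms P$. Hence $\Pi$ is the union of the curves of degree $0$ against $\lambda$.

Since $\Aut(\CC/F)$ acts trivially on $\NS(M')$, it preserves $\Pi$. So $\Pi$ descends to a subvariety of $M$, whose normalization is a Severi--Brauer threefold. By Example \ref{ex:SB}, $M$ is $4$-accessible, and by Lemma \ref{lem:model} so is $X$.
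\end{proof}

\section{Lifting to characteristic zero}\label{sec:lifting}

Let $\ms M_{2e}$ be the stack over $\Z[1/2]$ of pairs $(X\to S,H)$, where $X\to S$ is a smooth proper algebraic space with K3 fibers and $H\in\Pic_{X/S}(S)$ is primitive, nef and big of square $2e$ on geometric fibers. It is a Deligne--Mumford stack of finite type (Proposition 2.1 of \cite{Mau}; see also \cite{MP}). Its fiber over $\Q$ is smooth, and the geometric Picard group at a generic point of that fiber is $\Z H$.

We will have to lift points at which $\ms M_{2e}$ is not smooth. We use the following result of Deligne \cite{Del} and Ogus (1.4 and 2.2 of \cite{Og1}). Let $H$ be a primitive class on a K3 surface $X$ over an algebraically closed field of odd characteristic, with ring of Witt vectors $W$. Then the deformation space of $(X,H)$ is cut out by one equation in the deformation space $\operatorname{Spf}W[[t_1,\ldots,t_{20}]]$ of $X$, and its reduction modulo $p$ is either smooth or an ordinary double point.

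\begin{lem}\label{lem:lift}
Let $F$ be a field of characteristic $p>2$, and let $(X,H)\in\ms M_{2e}(F)$. There is a discrete valuation ring $A$ of characteristic $0$, with residue field $F'$ of degree at most $2$ over $F$, such that $(X,H)_{F'}$ lifts to $\ms M_{2e}(A)$.
\end{lem}
\begin{proof}
Let $C$ be a Cohen ring of $F$. Since $\HH^0(X,T_X)=\HH^2(X,T_X)=0$, the surface $X$ has a universal formal deformation over $C[[t_1,\ldots,t_{20}]]$. The Picard functor is unramified, so the locus over which $H$ extends is defined by an ideal $I$.

The formation of $I$ commutes with the faithfully flat base change to $W(\overline F)[[t_1,\ldots,t_{20}]]$. By the result just quoted, $I$ is generated by one element $g$, and the reduction $\overline g\in F[[t_1,\ldots,t_{20}]]$ has order $1$ or $2$.

Choose $c_1,\ldots,c_{20}\in C$ so that the initial form of $\overline g$ does not vanish on their reductions. By the Weierstrass preparation theorem,
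$$C'=C[[t]]/\bigl(g(c_1t,\ldots,c_{20}t)\bigr)$$
is free of rank $1$ or $2$ over $C$. The formal deformation of $(X,H)$ over $C'$ is effective because $\ms M_{2e}$ is algebraic. Take $A$ to be the normalization of the quotient of $C'$ by a minimal prime.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
By Lemmas \ref{lem:lift} and \ref{lem:spec}, we may assume that $F$ has characteristic $0$. By Corollary \ref{cor:generic} applied to $\ms M_{2e}\otimes\Q$, we may assume that $\Pic(X_{\overline F})=\Z H$. Descending $X$ to a finitely generated subfield and embedding that field in $\CC$, we arrive at the situation of Section \ref{sec:rankone}. The theorem follows from Propositions \ref{prop:I-III} and \ref{prop:II}.
\end{proof}

\section{An action of \texorpdfstring{$A_7$}{A7} on a supersingular K3 surface}\label{sec:action}

From now on, assume that $105$ is not a square modulo $p$. In particular $p\geq11$. Set
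$$(a,b)=\begin{cases}(4,3)&\text{if }p\equiv1,7\pmod{12},\\ (2,-3)&\text{if }p\equiv11\pmod{12},\\ (1,1)&\text{if }p\equiv5\pmod{12}.\end{cases}$$
In each case $-b$ is a nonzero square modulo $p$, and the equation $aey^2-z^2=b$ is (I), (II) or (III) respectively.

\begin{lem}\label{lem:form}
There is an integral binary quadratic form $Q$ of discriminant $105$ such that $\varphi=pQ$ is equivalent to $7x^2-15y^2$ over $\Z_3$ and $\Z_5$, and to $15x^2-7y^2$ over $\Z_7$.
\end{lem}
\begin{proof}
The four forms
$$\pm(x^2+xy-26y^2),\qquad\pm(2x^2+xy-13y^2)$$
have discriminant $105$ and leading coefficients $\epsilon=1,-1,2,-2$. The Legendre symbols of these coefficients modulo $3,5,7$ are
$$(+,+,+),\quad(-,+,-),\quad(-,-,+),\quad(+,-,-).$$
These are all the triples of signs with product $+1$. By quadratic reciprocity, the three symbols of $p$ have product $\left(\frac{105}{p}\right)=-1$. We can therefore choose $Q$ so that $\epsilon p$ has symbols $(+,-,+)$.

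These agree with $\left(\frac73\right)$, $\left(\frac75\right)$ and $\left(\frac{15}7\right)$. For odd $\ell$, a binary form over $\Z_\ell$ with unit leading coefficient is determined by that coefficient and its discriminant, both taken modulo squares of units. The two forms in the statement have discriminant $4\cdot105$, so the lemma follows.
\end{proof}

\begin{lem}\label{lem:ternary}
There are $D\in\Z^2$ and $z\in\Z$ with $a\varphi(D)-z^2=b$ and $\varphi(D)>0$.
\end{lem}
\begin{proof}
Let $T=a\varphi(x,y)-z^2$, an indefinite ternary form. We will use the fact that, for every prime $\ell$, a binary form over $\Z_\ell$ with unit discriminant represents every unit.

We first show that $T$ is unique in its genus. Over each $\Z_\ell$, it has an orthogonal summand that is a scalar multiple of a binary form $\psi$ with unit discriminant. For $\ell\nmid105$ take $\psi=Q$. For $\ell=3,5$ take $\psi=7ax^2-z^2$, and for $\ell=7$ take $\psi=15ax^2-z^2$. Products of two reflections in vectors of unit $\psi$-value are integral, and their spinor norms exhaust $\Z_\ell^\times$. The genus of $T$ thus consists of one spinor genus, and by Eichler's theorem of one class (Chapter 11 of \cite{Cas}).

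A nonzero integer that is represented everywhere locally is represented by some form in the genus (Chapter 9 of \cite{Cas}). It therefore suffices to find, for each $\ell$, an element $z\in\Z_\ell$ such that $\varphi$ represents $d=(z^2+b)/a$ over $\Z_\ell$.

For $\ell=p$, take $z=\sqrt{-b}$, so that $d=0$. For $\ell=2$, we have $\varphi\cong xy$ because $105\equiv1\pmod8$, and we take $z=1$. For $\ell\nmid210p$, take $z=0$, so that $d$ is a unit. For the remaining primes, use the following pairs $(z,d)$.
$$\begin{array}{c|ccc}
(a,b)&\ell=3&\ell=5&\ell=7\\ \hline
(4,3)&(1,1)&(3,3)&(1,1)\\
(2,-3)&(3,3)&(3,3)&(5,11)\\
(1,1)&(0,1)&(1,2)&(0,1)
\end{array}$$
These values of $d$ are represented, by Lemma \ref{lem:form}. Indeed, over $\Z_3$ the form $7x^2$ represents $1$ and $-15y^2$ represents $3$. Over $\Z_5$ the form $7x^2$ represents $2$ and $3$. Over $\Z_7$ the form $15x^2$ represents $1$ and $11$.

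Finally, $a\varphi(D)=z^2+b$ is a nonzero multiple of $p$ that is at least $-3$, so it is positive.
\end{proof}

For an even lattice $N$, write $q_N$ for the discriminant form on $N^\vee/N$. We write $\langle c_1,\ldots,c_n\rangle$ for the lattice with the indicated diagonal Gram matrix.

\begin{lem}\label{lem:omega}
There is an even negative definite lattice $\Omega$ of rank $20$ and determinant $105$, with a faithful action of $A_7$, such that
\begin{enumerate}
\item $\Omega$ contains no vector of square $-2$;
\item $A_7$ acts trivially on $\Omega^\vee/\Omega$;
\item the $\ell$-part of $q_\Omega$ is that of $\langle30\rangle$ for $\ell=3,5$, and that of $\langle14\rangle$ for $\ell=7$.
\end{enumerate}
\end{lem}
\begin{proof}
We use standard properties of the Golay code and of $M_{24}$, for which see Chapters 10 and 16 of \cite{CS}. Let $\Gamma$ be the Niemeier lattice of vectors $x/\sqrt2$, where $x\in\Z^{24}$ reduces modulo $2$ to a Golay codeword. It is even and unimodular, and its only roots are the vectors $\pm\sqrt2$ times a standard basis vector.

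The stabilizer in $M_{24}$ of an octad and a point outside it is $A_8\cong\GL_4(\mathbf F_2)$. Fixing in addition a point of the octad gives a subgroup $A_7$. Its orbits have lengths $1$ and $7$ on the octad, and $1$ and $15$ on the complement.

Codewords have weight $0$, $8$, $12$, $16$ or $24$. Hence the only proper nonempty unions of orbits that are codewords are the octad and its complement. The invariant lattice $P=\Gamma^{A_7}$ is therefore the set of $(x_1,x_2,x_3,x_4)\in\Z^4$ with $x_1\equiv x_2$ and $x_3\equiv x_4$ modulo $2$, with norm
$$\tfrac12(x_1^2+7x_2^2+x_3^2+15x_4^2).$$
That is,
$$P\cong\begin{pmatrix}2&1\\1&4\end{pmatrix}\oplus\begin{pmatrix}2&1\\1&8\end{pmatrix}.$$
This lattice has determinant $105$, and over $\Z[1/2]$ it becomes $\langle2,14,2,30\rangle$.

Let $\Omega$ be the orthogonal complement of $P$ in $\Gamma$, with the sign of the form reversed. No root of $\Gamma$ is orthogonal to $(1,\ldots,1)/\sqrt2\in P$, which gives (1). Since $\Gamma$ is unimodular, there is an equivariant isomorphism $\Omega^\vee/\Omega\cong P^\vee/P$. Because we reversed the sign, it identifies $q_\Omega$ with $q_P$. This gives (2) and (3).
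\end{proof}

\begin{prop}\label{prop:action}
There are a K3 surface $X$ over $k$ with a faithful action of $A_7$ and an invariant primitive nef class $H\in\Pic(X)$, with $H^2=2e>0$, such that $p$ divides $e$ and $aey^2-z^2=b$ has an integer solution.
\end{prop}
\begin{proof}
Let $B$ be the lattice $\Z^2$ with norm $2\varphi$. It is even of signature $(1,1)$, and its discriminant group is $\Z/105\oplus(\Z/p)^2$. By Lemma \ref{lem:form}, it is $\langle14,-30\rangle$ over $\Z_3$ and $\Z_5$, and $\langle30,-14\rangle$ over $\Z_7$. The prime-to-$p$ part of $q_B$ is thus isomorphic to $-q_\Omega$.

Gluing along such an isomorphism (Section 1.5 of \cite{Nik}) gives an even overlattice
$$N\supset B\oplus\Omega$$
in which $B$ and $\Omega$ are primitive. It has signature $(1,21)$ and discriminant group $(\Z/p)^2$. By Lemma \ref{lem:omega}(2), the action of $A_7$ on $\Omega$ extends to $N$, trivially on $B$ and on $N^\vee/N$.

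Write the vector $D\in B$ of Lemma \ref{lem:ternary} as $yH$, with $H$ primitive in $B$ and hence in $N$. Then $e=\varphi(H)$ is a positive multiple of $p$, and $aey^2-z^2=b$.

The hyperplanes orthogonal to the $(-2)$-vectors of $N$ are locally finite in the cone of vectors of positive square. None of them contains $B$, by Lemma \ref{lem:omega}(1). A general point of $B\otimes\R$ close to $H$ therefore lies in an open Weyl chamber $\ms C$ whose closure contains $H$. This point is fixed by $A_7$, so $A_7$ preserves $\ms C$.

Let $X$ be the supersingular K3 surface over $k$ of Artin invariant $1$. An even lattice of signature $(1,21)$ with discriminant group $(\Z/p)^2$ is unique up to isometry (Section 1 of \cite{RS}), so $N\cong\NS(X)$. Changing the isometry by a sign and by reflections, we may assume that $\ms C$ is the ample cone. Then $H$ is nef.

For $p>3$, Ogus's Torelli theorem implies that an isometry of $\NS(X)$ that preserves the ample cone and acts trivially on the discriminant group is induced by a unique automorphism of $X$ (Theorem II of \cite{Og2}; see Section 3 of \cite{OS} for this formulation). This gives the required action.
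\end{proof}

\begin{example}
Here are suitable choices for the first three primes. Each of the three equations occurs.
$$\begin{array}{c|c|c|c|c}
p&Q&H&e&\text{equation}\\ \hline
11&2x^2+xy-13y^2&(14,1)&4323&2e-93^2=-3\\
17&-x^2-xy+26y^2&(0,1)&442&e-21^2=1\\
19&-2x^2-xy+13y^2&(2,1)&57&4e-15^2=3
\end{array}$$
\end{example}

\section{Reduction of the septic to two parameters}\label{sec:septic}

We keep the assumption on $p$ and write $G=A_7$.

\begin{thm}\label{thm:descent}
Let $L/F$ be a Galois extension with group $G$, where $F$ contains $k$. There is a $6$-tower $F'/F$ such that $L'=L\otimes_FF'$ is a field and
$$L'=E\otimes_{E^G}F'$$
for a $G$-stable subfield $E\subset L'$ of transcendence degree at most $2$ over $k$. If $p\not\equiv5\pmod{12}$, then $F'$ can be obtained from $F$ by successively adjoining square and cube roots.
\end{thm}
\begin{proof}
Let $(X,H)$ be as in Proposition \ref{prop:action}, and form the twist
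$$X'=(X\times_k\Spec L)/G.$$
This is a K3 surface over $F$. The invariant class $H$ descends to $\Pic_{X'/F}(F)$, and $e\nmid15$ because $p$ divides $e$. By Theorem \ref{thmB}, $X'$ has a point over a $6$-tower $F'$. If $p\not\equiv5\pmod{12}$, we may take $F'$ to be a $4$-tower. By the formulas of Cardano and Ferrari, we may then enlarge it to a tower of square and cube roots.

The group $G$ has no proper subgroup of index at most $6$, so the Galois group does not drop at any step of the tower. Thus $L'$ is a field, Galois over $F'$ with group $G$. The $F'$-point of $X'$ pulls back to a $G$-equivariant $k$-morphism
$$\Spec L'\to X.$$
Let $\xi\in X$ be its image and $E=k(\xi)\subset L'$ the residue field. This is a $G$-stable subfield of transcendence degree at most $2$.

We claim that $G$ acts faithfully on $E$. If not, then it acts trivially, being simple. It then fixes the closure of $\xi$ pointwise, and in particular it fixes a closed point $x\in X$. Since $p$ does not divide the order of $G$, the action on $T_xX$ is faithful. As $G$ is perfect, it embeds in $\SL_2(k)$. This is impossible, because $\SL_2(k)$ has only one element of order $2$.

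So $E/E^G$ is Galois with group $G$. The map $E\otimes_{E^G}F'\to L'$ is a map of $G$-Galois algebras over $F'$, and hence is an isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Let $L$ be the splitting field of $f$, and let $F=L^{A_7}$. The field $F$ is obtained from $K$ by adjoining a square root of the discriminant. Take $F'$ and $E$ as in Theorem \ref{thm:descent}, and set $K'=F'$. The Galois group of $f$ over $K'$ is $A_7$, so $f$ is irreducible over $K'$.

Let $A_6\subset G$ be the stabilizer of a root $x_1$ of $f$. Taking invariants gives
$$K'(x_1)=E^{A_6}\otimes_{E^G}K'.$$
A primitive element $\theta$ of $E^{A_6}/E^G$ therefore generates $K'(x_1)$ over $K'$. Its minimal polynomial has coefficients in $E^G$, which has transcendence degree at most $2$ over $k$.

It remains to bound the resolvent degree. Each step of $K'/K$ is separable of degree at most $6$. Since $\RD_p(6)\leq\RD_0(6)\leq2$, each step is contained in a tower of extensions that descend to transcendence degree at most $2$. The last extension $K'(x_1)/K'$ descends to $E^G$. Hence $\RD_p(7)\leq2$.
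\end{proof}

\begin{remark}
The argument says nothing about characteristic $0$, or about the primes $p>7$ modulo which $105$ is a square. In those characteristics $A_7$ does not act faithfully on any K3 surface \cite{Muk,OS}. Nor do our constructions form a bounded family from which one could pass to characteristic $0$, since the degree of $H$ is divisible by $p$.
\end{remark}

\end{document}
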